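\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\1}{\mathbf 1}
\newcommand{\h}{\mathbf h}
\newcommand{\e}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\fvs}{fvs}
\DeclareMathOperator{\wall}{wall}
\DeclareMathOperator{\free}{free}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Seymour's bound is tight]{Seymour's bound for fractional packings of directed cycles is tight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $n$-vertex digraphs whose smallest feedback vertex set exceeds the largest fractional packing of directed cycles by a factor $\Omega(\log n\log\log n)$. This matches Seymour's upper bound from 1995. It follows that the optimal loss of directed low-diameter decompositions is $\Theta(\log n\log\log n)$. The proof rests on a stability theorem for monotone hierarchical partitions of the cube, which is derived from a regular skeleton measure.
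\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a finite digraph. A \emph{feedback vertex set} is a set of vertices that meets every directed cycle, and $\fvs(G)$ is the least size of such a set. Its linear relaxation $\fvs^*(G)$ is the least total mass of non-negative vertex weights that give every directed cycle weight at least $1$. By duality, this is also the largest value of a fractional packing of directed cycles. The \emph{girth} of $G$ is the length of a shortest directed cycle. If $G$ has $n$ vertices and girth $g$, then $\fvs^*(G)\le n/g$.

Seymour~\cite{Sey} proved that $\fvs(G)=O(k\log k\log\log k)$ when $k=\fvs^*(G)\ge 3$. The algorithmic form of his theorem~\cite{ENSS} gives an $O(\log n\log\log n)$ approximation for directed feedback sets. An example of Alon and Seymour (see~\cite{Sey}) shows that $\Omega(k\log k)$ vertices may be needed, which leaves open whether the factor $\log\log k$ can be removed.

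The same question arises for the directed low-diameter decompositions of Bernstein, Nanongkai and Wulff-Nilsen~\cite{BNW}. Given a digraph with arc lengths $\ell$ and a parameter $D$, a decomposition with \emph{loss} $L$ is a random set of arcs with two properties. It contains each arc $e$ with probability at most $L\ell(e)/D$. After its removal, any two vertices in a common strong component are within original distance $D$ of each other. Bringmann, Fischer, Haeupler and Latypov~\cite{BFHL} obtained loss $O(\log n\log\log n)$, against a lower bound of $\Omega(\log n)$. See~\cite{Li} for another proof and~\cite{AF} for special classes of digraphs. Haeupler, Hlad\'ik, Wang and Zhang~\cite{HHWZ} raised the possibility that the additional factor is necessary. We show that it is.

\begin{theorem}\label{thm:main}
There is a universal constant $c>0$ such that for every sufficiently large $n$ some $n$-vertex digraph $G$ satisfies
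\[
\fvs(G)\ge c\cdot \fvs^*(G)\log n\log\log n>0 .
\]
\end{theorem}

In these examples $\fvs^*(G)\le n$, and $\fvs^*(G)\to\infty$ by Seymour's theorem. Thus his bound is also tight as a function of $k$.

\begin{corollary}\label{cor:main}
Over $n$-vertex digraphs, the worst integrality gap of the cycle relaxation for feedback arc set and the optimal loss of directed low-diameter decompositions are both $\Theta(\log n\log\log n)$.
\end{corollary}

In undirected graphs the corresponding $\log\log n$ factor was removed in~\cite{FRT,Bar04}. Bartal's related Ramsey decomposition~\cite{Bar21} underlies Mendel's regular form~\cite{Men} of the ultrametric skeleton theorem~\cite{MN}. The idea of~\cite{Men} is to work with a hierarchy of clusters that contain balls, and to correct the masses along the tree so that the resulting measure is controlled both from above and from below. Our proof of the lower bound has a similar feature. In our digraphs a small feedback set yields hierarchical partitions of a cube. A measure with two-sided control, carried by points that are well inside their cells, shows that the volumes of the cells are stable when their boundaries move.

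To state this, let $M=2^K$ with $K\ge1$, let $Q=M^4$, and let $R>Q$ be an integer. The coordinates of the cube $\{0,\dots,R-1\}^M$ are indexed by the integer interval $[0,M)$. A \emph{hierarchy} is a sequence $\Lambda=(\Lambda_0,\dots,\Lambda_M)$ of coordinatewise non-decreasing integer-valued functions on the cube, where $\Lambda_t(x)$ depends only on $x_{<t}=(x_0,\dots,x_{t-1})$. For a uniformly random $x$, let $\mu_s(\Lambda)$ be the law of $(\Lambda_0(x),\dots,\Lambda_s(x))$, and put
\[
p(\Lambda)=\P\bigl(x+\1\text{ is in the cube and }\Lambda(x+\1)\ne\Lambda(x)\bigr),\qquad
\bar p(\Lambda)=p(\Lambda)+\frac MR .
\]
Here $\1$ is the all-ones vector.

A \emph{block} is a dyadic subinterval $I$ of $[0,M)$. Let $\h_I$ be the vector that equals $Q/|I|$ on $I$ and $0$ elsewhere. Two hierarchies $\Lambda,\Lambda'$ are \emph{$I$-close} if $\Lambda_t(x)\ge\Lambda'_t(y)$ and $\Lambda'_t(x)\ge\Lambda_t(y)$ for all $t$ and all $x,y$ in the cube with $y_{<t}=(x-\h_I)_{<t}$. For $1\le s<M$, the binary expansion of $s$ partitions $[0,s)$ into consecutive blocks $I_1,\dots,I_{r(s)}$ of strictly decreasing lengths. We call them the \emph{blocks of $s$}.

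\begin{theorem}[Stability of cell volumes]\label{thm:stab}
For every $\delta\in(0,1/2)$ there is $C_\delta<\infty$, independent of $M$ and $R$, with the following property. One can assign to every hierarchy $\Lambda$ numbers $X_{s,i}(\Lambda)\ge0$, for $1\le s<M$ and $0\le i\le r(s)$, such that:
\begin{itemize}
\item $\sum_{s,i}X_{s,i}(\Lambda)\le C_\delta Q\bar p(\Lambda)$.
\item If $I_1,\dots,I_r$ are the blocks of $s$, and $\Lambda^{i-1},\Lambda^i$ are $I_i$-close for $1\le i\le r$, then
\[
d_{\mathrm{TV}}\bigl(\mu_s(\Lambda^0),\mu_s(\Lambda^r)\bigr)\le\delta+\sum_{i=0}^rX_{s,i}(\Lambda^i).
\]
\end{itemize}
\end{theorem}

Suppose that $Q\bar p\approx\e M$. A given point then changes its cell with probability of order $\e$ in each of about $K/2$ steps, so the direct estimate of the distance is $O(\e K)$. Theorem~\ref{thm:stab} removes the factor $K$, which becomes the $\log\log n$ of Theorem~\ref{thm:main}.

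Section~\ref{sec:trace} contains a trace lemma, and Section~\ref{sec:walls} applies it along the tree of blocks. The skeleton measure is constructed in Section~\ref{sec:stab}, where Theorem~\ref{thm:stab} is proved. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:main}.

\section{A trace lemma}\label{sec:trace}

Informally, we spread the boundary of a partition over its cells as evenly as a bounded flow allows. The resulting density is large where the cells are thin. Elsewhere, a function of small variation cannot concentrate near the boundary.

For a finite set $J$, equip the torus $\T^J=(\Z/R\Z)^J$ with the uniform probability measure, and give every edge $\{x,x+e_i\}$ the \emph{weight} $QR^{-|J|}$. For $y\le y'$ in $\Z^J$ fix a monotone lattice path from $y$ to $y'$ whose sequence of steps depends only on $y'-y$. We call it the \emph{staircase}. If $0\le v\le hQ\1$, then the staircase from a uniformly random $x$ to $x+v$ contains on average at most $hw$ edges from any edge set of weight $w$. Equality holds when $v=hQ\1$.

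Suppose that some edges are designated as \emph{walls}. For $A\subseteq\T^J$, let $\wall(A)$ be the weight of the walls, each counted once for every endpoint in $A$. Let $\free(A)$ be the weight of the non-wall edges with exactly one endpoint in $A$, and put $\sigma(A)=\wall(A)-\free(A)$. For a function $u$, let $\|\nabla u\|$ be the weighted sum of $|u(x)-u(y)|$ over the non-wall edges. Thus $\|\nabla u\|=\int\free(\{u>t\})\,dt$.

The next lemma is a case of Fujishige's minimum-norm base~\cite{Fuj}.

\begin{lemma}\label{lem:H}
There is $H:\T^J\to[0,\infty)$ such that for every $A\subseteq \T^J$,
\begin{equation}\label{eq:H}
\sigma(A)\le\E[H1_A]\le\wall(A)+\free(A),
\end{equation}
with equality on the left when $A=\{H>\lambda\}$ for some $\lambda$.
\end{lemma}

\begin{proof}
Consider flows of absolute value at most $1$ on the non-wall edges. For such a flow, let $H(x)/Q$ be the number of walls at $x$ minus the net flow out of $x$. Summing over $A$ gives~\eqref{eq:H}. Choose a flow minimizing $\E H^2$. If $\{x,y\}$ is a non-wall edge and $H(x)>H(y)$, then the flow from $x$ to $y$ equals $1$, since otherwise increasing it would lower $\E H^2$. This gives the equality. It also gives $\E[H1_{\{H<0\}}]\ge0$, so $H\ge0$.
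\end{proof}

Write $\Phi(\lambda)=\E\min\{H,\lambda\}$.

\begin{corollary}\label{cor:trace}
Let $hQ$ be a positive integer and $0\le\lambda\le1/(2h)$. Let $N$ be the set of $x$ for which one of the two staircases joining $x$ to $x\pm2hQ\1$ contains a wall. Then every $u:\T^J\to[0,\beta]$ satisfies
\[
\E[u1_N]\le8h\|\nabla u\|+4h\lambda\,\E u+4h\beta\bigl(\Phi(1/h)-\Phi(\lambda)\bigr).
\]
\end{corollary}

\begin{proof}
By integrating over level sets, it suffices to treat $u=1_A$ and $\beta=1$. Let $T=\{H>1/h\}$ and $A'=A\setminus T$. Let $w_1$ be the weight of the non-wall edges from $A'$ to $T$, and $w_2\le\free(A)$ the weight of those from $A'$ to $(A\cup T)^c$. By Lemma~\ref{lem:H},
\[
\wall(A')+w_1-w_2=\sigma(T\cup A')-\sigma(T)\le\E[H1_{A'}].
\]
If $x\in A'\cap N$, then one of its staircases contains a wall incident to $A'$ or a non-wall edge leaving $A'$. Hence
\begin{align*}
\P(A\cap N)&\le\P(T)+4h\bigl(\wall(A')+w_1+w_2\bigr)\\
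&\le\P(T)+4h\,\E[H1_{A'}]+8h\free(A).
\end{align*}
Finally, $1\le4h(1/h-\lambda)$, and
\[
(1/h-\lambda)\P(T)+\E[H1_{A'}]\le\lambda\P(A)+\Phi(1/h)-\Phi(\lambda).\qedhere
\]
\end{proof}

\section{Walls and dyadic blocks}\label{sec:walls}

Fix a hierarchy $\Lambda$ and extend it periodically to $\Z^M$. For $y\le y'$, the box $[y,y']$ is \emph{$t$-whole} if $\lfloor y_i/R\rfloor=\lfloor y'_i/R\rfloor$ for all $i<t$ and $\Lambda_k(y)=\Lambda_k(y')$ for all $k\le t$. Otherwise it is \emph{$t$-cut}. By monotonicity, sub-boxes of a $t$-whole box are $t$-whole. If $[y,y']$ and $[y',y'']$ are $t$-whole, so is $[y,y'']$. For $I$-close hierarchies,
\begin{equation}\label{eq:close}
[y-\h_I,y'+\h_I]\text{ is $t$-whole for }\Lambda\ \Longrightarrow\ [y,y']\text{ is $t$-whole for }\Lambda',
\end{equation}
and in this case $\Lambda_k=\Lambda'_k$ on $[y,y']$ for $k\le t$.

All events below are periodic, and $x$ is uniform in $\T^{[0,M)}$. The box $[x,x+\1]$ is $M$-cut with probability at most $\bar p$. Call $x$ \emph{exposed} if $[x-3M\1,x+3M\1]$ is $M$-cut. This has probability at most $6M\bar p$.

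Put $\rho_k=M+1-k$, and let $F_t$ be the set of $x$ such that $[x-\rho_k\1,x+\rho_k\1]$ is $k$-cut for some $k\le t$. An edge is a \emph{$t$-wall} if, for some $k\le t$, exactly one of its endpoints lies in $F_k$. The sets of $t$-walls increase with $t$, and they depend only on the first $t$ coordinates.

\begin{proposition}\label{prop:walls}
\leavevmode
\begin{enumerate}[label=(\Alph*)]
\item If $[y,y']$ is $t$-cut and at least one of $y,y'$ is not exposed, then the staircase from $y$ to $y'$ contains a $t$-wall.
\item If $[y,y']$ is $t$-whole and neither $y$ nor $y'$ is exposed, then this staircase contains no $t$-wall.
\item The total weight $\omega$ of the $M$-walls is at most $4Q\bar p$.
\end{enumerate}
\end{proposition}

\begin{proof}
(A) Some edge of the staircase is $t$-cut, so its endpoints lie in $F_t$. A point that is not exposed lies outside $F_t$.

(B) The box $[y-3M\1,y'+3M\1]$ is $t$-whole, so $[y,y']$ misses $F_t$.

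(C) Consider the staircase from $x$ to $x+\1$. Its points outside $F_t$ are consecutive, as one sees by concatenating their boxes. Hence it contains at most two $t$-walls that are not $(t-1)$-walls. Suppose that it contains one, with endpoints $y\notin F_t$ and $y'\in F_t\setminus F_{t-1}$. The box $[x-\rho_t\1,x+(\rho_t+1)\1]$ is $t$-cut because of $y'$, and $(t-1)$-whole because $y\notin F_{t-1}$. Its sub-box $[x-(\rho_t-1)\1,x+\rho_t\1]$ is $t$-whole because $y\notin F_t$. So one of the two boxes $[x,x+\1]\pm\rho_t\1$ is $t$-cut and $(t-1)$-whole. Taking expectations and summing over $t$ gives $\omega/Q\le4\bar p$.
\end{proof}

We write $\E_a$, $\P_a$ and $\Var_a$ when conditioning on $x_{<a}$. For a block $J=[a,b)$ and fixed $x_{<a}$, apply Section~\ref{sec:trace} to $\T^J$ with the $b$-walls. Denote the resulting objects by $\sigma_J$, $H_J$, $\Phi_J$, and denote the weight of these walls by $\omega(J)$. So $\omega(J)$ and $\Phi_J$ are functions of $x_{<a}$, and $\E_aH_J=2\omega(J)$.

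Suppose that $J$ has left and right children $J_0=[a,m)$ and $J_1=[m,b)$. Let $\xi(J)$ be the weight in $\T^J$ of the $b$-walls with direction in $J_0$ that are not $m$-walls. Then
\begin{equation}\label{eq:omega}
\omega(J)=\omega(J_0)+\E_a\omega(J_1)+\xi(J).
\end{equation}
For singletons put $\xi(J)=\omega(J)$. Summing over all blocks gives $\sum_J\E\xi(J)=\omega$.

\begin{lemma}\label{lem:order}
For $\lambda\ge0$ we have $\Phi_J(\lambda)\ge\E_a\min\{H_{J_0}+H_{J_1},\lambda\}$. In particular,
\begin{equation}\label{eq:super}
\Phi_J(2\lambda)\ge\Phi_{J_0}(\lambda)+\E_a\Phi_{J_1}(\lambda).
\end{equation}
\end{lemma}

\begin{proof}
Let $A=\{H_J>\lambda\}$. Turning an edge into a wall increases $\sigma_J(A)$ by at most twice its weight. Applying~\eqref{eq:H} to the slices of $A$ in the directions $J_0$, and to those in the directions $J_1$, therefore gives
\[
\E_a[H_J1_A]=\sigma_J(A)\le\E_a[(H_{J_0}+H_{J_1})1_A]+2\xi(J).
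\]
Thus $\E_a(H_J-\lambda)_+\le\E_a(H_{J_0}+H_{J_1}-\lambda)_++2\xi(J)$. Subtract this from the identity $\E_aH_J=\E_a(H_{J_0}+H_{J_1})+2\xi(J)$, which is~\eqref{eq:omega}.
\end{proof}

Fix $\kappa\in(0,1/100)$. Until the end of Section~\ref{sec:stab}, $C$ denotes constants that depend only on $\kappa$. A \emph{left block} is a block $I=[a,b)$ that is the left child of its parent $\hat I$. Given $x_{<a}$, call $I$ \emph{light} if $\P_a(H_I>\kappa|I|/2)\le1/2$, and \emph{heavy} otherwise. Define
\[
Y_I=\xi(\hat I)+\sum_{J\subseteq I}\Bigl(\frac{|J|}{|I|}\Bigr)^{1/2}\E_a\bigl[\xi(J)+\Phi_J(|I|)-\Phi_J(\kappa|J|)\bigr],
\]
where $J$ runs over blocks.

\begin{lemma}\label{lem:sum}
Summing over all left blocks, $\sum_I\E[Y_I1_{\{I\text{ light}\}}]\le C\omega$.
\end{lemma}

\begin{proof}
We first show that for $y\ge\kappa$,
\begin{equation}\label{eq:tail}
\sum_I|I|\,\P\bigl(I\text{ light},\ H_I>y|I|\bigr)\le C\omega/y .
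\end{equation}
For $J=[a,b)$ put $\zeta_J=\exp(-H_J/(y|J|))$ and $m_J=\E_a\zeta_J$. Use the subscripts $0,1$ for the children of $J$. Since $1-e^{-t}=\int_0^\infty\min\{t,\lambda\}e^{-\lambda}d\lambda$, Lemma~\ref{lem:order} gives
\[
m_J\le\E_a\sqrt{\zeta_0\zeta_1}\le\tfrac12(m_0+\E_am_1)-\tfrac18\E_a(\zeta_0-\zeta_1)^2 .
\]
By Jensen's inequality, $\E_a(\zeta_0-\zeta_1)^2\ge\E_a(\zeta_0-m_1)^2$. The function $\psi(m)=2-m-m^2$ is concave and has slope at most $-1$ on $[0,1]$. Hence
\begin{align*}
\psi(m_J)-\tfrac12\bigl(\psi(m_0)+\E_a\psi(m_1)\bigr)
&\ge\tfrac12\Var_a(m_1)+\tfrac18\E_a(\zeta_0-m_1)^2\\
&\ge\tfrac1{16}\Var_a(\zeta_0).
\end{align*}
Multiply by $|J|$, take expectations and sum over $J$. The left side telescopes. As $0\le\psi(m)\le3(1-m)$ on $[0,1]$, we get $\sum_{I=[a,b)}|I|\,\E\Var_a(\zeta_I)\le48\omega/y$. If $I$ is light, then $\P_a(\zeta_I\ge e^{-1/2})\ge1/2$, so $\P_a(H_I>y|I|)\le C\Var_a(\zeta_I)$. This proves~\eqref{eq:tail}.

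The terms of $Y_I$ involving $\xi$ contribute at most $C\omega$ in total. For the other terms, fix $j$ and consider the blocks $J\subseteq I$ with $|J|=2^{-j}|I|$. By~\eqref{eq:super},
\begin{multline*}
\sum_J\E_a\bigl[\Phi_J(|I|)-\Phi_J(\kappa|J|)\bigr]\\
\le\bigl[\Phi_I(2^j|I|)-\Phi_I(\kappa|I|)\bigr]+\Bigl[\Phi_I(\kappa|I|)-\sum_J\E_a\Phi_J(\kappa|J|)\Bigr].
\end{multline*}
Integrating~\eqref{eq:tail} over $y\in[\kappa,2^j]$ shows that the first brackets of the light blocks have total expectation at most $C(j+1)\omega$. The second brackets are non-negative for all blocks $I$ of length at least $2^j$. The numbers $\sum_{|J|=2^k}\E\Phi_J(\kappa2^k)$ increase with $k$ and lie in $[0,2\omega]$, so the second brackets have total expectation at most $2j\omega$. Multiply by $2^{-j/2}$ and sum over $j$.
\end{proof}

Put $\rho=\lceil16/\kappa\rceil$. Primes mark quantities defined from a second hierarchy $\Lambda'$.

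\begin{lemma}\label{lem:heavy}
Let $I=[a,b)$ be a left block, and let $\Lambda,\Lambda'$ be $I$-close (possibly equal). The probability that $I$ is heavy for $\Lambda$ while $\omega'(I)<|I|/(32\rho)$ is at most $CM(\bar p+\bar p')$.
\end{lemma}

\begin{proof}
Fix $x_{<a}$ in this event and write $\h=\h_I$. Let $A\subseteq\T^I$ be the set where $[x-\rho\h-3M\1,x+\rho\h+3M\1]$ is $b$-whole for $\Lambda$. No $b$-wall touches $A$. On the staircase from $x$ to $x+\rho\h$ the points of $A$ are consecutive, so $\rho\free(A)/|I|\le2$. By~\eqref{eq:H} and Markov's inequality,
\[
\P_a\bigl(A\cap\{H_I>\kappa|I|/2\}\bigr)\le\frac4{\rho\kappa}\le\frac14 .
\]
Since $I$ is heavy, $\P_a(A^c)\ge1/4$.

Let $x\notin A$. Suppose that $x\pm\rho\h$ are not exposed for $\Lambda$ and that $x-(\rho+1)\h$ is not exposed for $\Lambda'$. By~\eqref{eq:close} and Proposition~\ref{prop:walls}(A), the staircase from $x-(\rho+1)\h$ to $x+(\rho+1)\h$ then contains a $b$-wall of $\Lambda'$. This has conditional probability at most $2(\rho+1)\omega'(I)/|I|\le1/8$. So one of the three points is exposed with conditional probability at least $1/8$. Markov's inequality completes the proof.
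\end{proof}

We also need to know that $\Lambda_s$ is usually predictable from the earlier labels. For each value $\mathsf c$ of $\Lambda_{<s}=(\Lambda_0,\dots,\Lambda_{s-1})$, fix a most likely value $\lambda_s(\mathsf c)$ of $\Lambda_s$ given $\Lambda_{<s}=\mathsf c$. Put $\alpha_s(\Lambda)=\P(\Lambda_s\ne\lambda_s(\Lambda_{<s}))$.

\begin{lemma}\label{lem:entropy}
$\sum_{s=1}^M\alpha_s(\Lambda)\le2Rp+3M\bar p$.
\end{lemma}

\begin{proof}
Let $A$ be a level set of $\Lambda$ in the cube, and let $A_t$ consist of those $x$ with $[x,x+e_0+\dots+e_{t-1}]\subseteq A$. By monotonicity, $\sum_A\P(A_M)\ge1-\bar p$. Let $\pi_t$ be the projection that deletes coordinate $t$. Every line in direction $t$ that meets $A_t$ contains a point of $A_t\setminus A_{t+1}$, so $|A_t|-|A_{t+1}|\ge|\pi_tA_M|$. The Loomis--Whitney inequality~\cite{LW} states that $\prod_t|\pi_tA_M|\ge|A_M|^{M-1}$. Together with the arithmetic--geometric mean inequality, it gives
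\[
\P(A)-\P(A_M)\ge\frac MR\P(A_M)^{1-1/M}\ge\frac{\P(A_M)}R\Bigl(M+\ln\frac1{\P(A)}\Bigr).
\]
Summing over $A$ yields $\sum_A\P(A_M)\ln(1/\P(A))\le Rp+M\bar p$. A value other than $\lambda_s(\mathsf c)$ has conditional probability at most $1/2$. So on $A$ the number of $s$ with $\Lambda_s\ne\lambda_s(\Lambda_{<s})$ is at most $\log_2(1/\P(A))$. Use this bound on $A_M$, and the bound $M$ on $A\setminus A_M$.
\end{proof}

\section{Proof of the stability theorem}\label{sec:stab}

Fix a left block $I=[a_0,b_0)$ and $I$-close hierarchies $\Lambda,\Lambda'$. Write $\h=\h_I$ and $h=1/|I|$. The \emph{skeleton} at stage $t$ is
\[
S_t=\{x:\ [x-\h,x+\h]\text{ is $t$-whole for both $\Lambda$ and $\Lambda'$}\}.
\]
These sets decrease with $t$, and $S_{a_0}$ is the whole torus. An \emph{error term} is a non-negative function of $x_{<a_0}$ that is bounded by $Ch(Y_I+Y'_I)$ plus a non-negative function of expectation at most $CM^2(\bar p+\bar p')$.

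\begin{lemma}[Regular skeleton measure]\label{lem:skeleton}
There are an error term $\cR$ and a function $W$ of $x_{<b_0}$ with $1_{S_{b_0}}\le W\le2\cdot1_{S_{b_0}}$, such that for every $x_{<a_0}$ and every $u:\T^I\to[-1,1]$,
\[
\bigl|\E_{a_0}[(W-1)u]\bigr|\le16h\|\nabla u\|+160\kappa\Var_{a_0}(u)+\cR .
\]
This holds whether $\|\nabla u\|$ is computed with the $b_0$-walls of $\Lambda$ or with those of $\Lambda'$.
\end{lemma}

\begin{proof}
The definition of $W$ will be symmetric in the two hierarchies, so it suffices to treat the walls of $\Lambda$. A block $J=[a,b)\subseteq I$ has \emph{depth} $j$ if $|J|=2^{-j}|I|$. Put $\kappa_j=4\kappa2^{-j}$ and $\beta_j=2^{-j/2}$.

\smallskip\noindent\emph{The set removed in one block.}
Let $\mathbf v$ and $\mathbf w$ be the restrictions of $\h$ to $[a_0,a)$ and to $J$. Let $T_J$ be the set of $x\in S_a$ such that, for one of the hierarchies, either $x$ is exposed or one of the boxes $x+i\mathbf w+[-\mathbf v,\mathbf v]$, $i\in\{0,\pm1,\pm2\}$, is $b$-cut. Let $N_J\subseteq\T^J$ be the set of Corollary~\ref{cor:trace} for the $b$-walls of $\Lambda$.

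We claim that $S_a\setminus S_b\subseteq N_J\cup T_J$. Let $x\in S_a\setminus(N_J\cup T_J)$. By Proposition~\ref{prop:walls}(A), $[x-2\mathbf w,x+2\mathbf w]$ is $b$-whole for $\Lambda$. By concatenation, so is $[x-2\mathbf w-\mathbf v,x+2\mathbf w+\mathbf v]$. By~\eqref{eq:close}, $[x-\mathbf w,x+\mathbf w]$ is $b$-whole for $\Lambda'$, and a further concatenation gives $x\in S_b$.

Define
\[
\eta_J=4h\bigl(\Phi_J(|I|)-\Phi_J(\kappa|J|)\bigr)+h\xi(J)+\P_a(T_J).
\]
Corollary~\ref{cor:trace} with $\lambda=\kappa|J|$ shows that on $S_a$, every $u:\T^J\to[0,\beta]$ satisfies
\begin{equation}\label{eq:removed}
\E_a[u1_{S_b^c}]\le8h\|\nabla u\|+\kappa_j\E_au+\beta\eta_J .
\end{equation}

We next check that
\begin{equation}\label{eq:error}
\sum_{J\subseteq I}\beta_{\operatorname{depth}(J)}\E_{a_0}\eta_J\quad\text{is an error term.}
\end{equation}
Only the probabilities of the sets $T_J$ need attention. The five boxes in the definition of $T_J$ are $a$-whole. Suppose that one of them is $b$-cut and that its two corners are not exposed. By Proposition~\ref{prop:walls}, its staircase contains a $b$-wall that is not an $a$-wall, with direction $i\in[a_0,a)$. This edge is counted in $\xi(J')$ or $\xi'(J')$, where $J'$ is the smallest block containing $i$ and $J$. Different blocks $J$ of the same depth give disjoint sets of edges. So, apart from exposure events, the sum of $\P_{a_0}(T_J)$ over the blocks of depth $j$ is at most
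\[
10h\sum_{\operatorname{depth}(J')<j}\E_{a_0}\bigl[\xi(J')+\xi'(J')\bigr].
\]
There are $O(M)$ exposure events in all, each of probability at most $6M(\bar p+\bar p')$. Since $\beta_j$ decreases geometrically, \eqref{eq:error} follows.

\smallskip\noindent\emph{The measure.}
Working from the leaves upward, define a function $W_J$ of $x_{<b}$ such that
\begin{equation}\label{eq:W}
1_{S_b}\le W_J\le e^{2\kappa_j}1_{S_b},\qquad\E_aW_J=\min\{1,e^{2\kappa_j}\P_a(S_b)\}.
\end{equation}
Start from $1_{S_b}$ if $J$ is a singleton, and from $W_{J_0}W_{J_1}$ otherwise. This function satisfies the pointwise bounds, because $2\kappa_{j+1}=\kappa_j$, and its conditional mean is at most $1$. Raise it within the pointwise bounds until the mean is as required.

By~\eqref{eq:removed}, $\P_a(S_b^c)\le\kappa_j+\eta_J$ on $S_a$. Since $e^{2\kappa_j}(1-\kappa_j)\ge1$ and $e^{2\kappa_j}\le2$,
\begin{equation}\label{eq:deficit}
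0\le1-\E_aW_J\le2\eta_J\quad\text{on }S_a .
\end{equation}

\smallskip\noindent\emph{The induction.}
We prove that on $S_a$, every $u:\T^J\to[-\beta_j,\beta_j]$ satisfies
\begin{equation}\label{eq:ind}
\bigl|\E_a[(W_J-1)u]\bigr|\le e^{2\kappa_j}\bigl(8h\|\nabla u\|+80\kappa\beta_j\Var_a(u)+\cR_J\bigr),
\end{equation}
where $\cR_J=20\beta_j\eta_J+30\sum_{J'\subsetneq J}\beta_{\operatorname{depth}(J')}\E_a\eta_{J'}$. By~\eqref{eq:error}, the case $J=I$ proves the lemma with $W=W_I$.

Write $u=\E_au+v+w$, where $v$ is $u-\E_au$ truncated to $[-\beta_{j+1},\beta_{j+1}]$. Both $v$ and $w$ are non-decreasing functions of $u$, so $\|\nabla v\|+\|\nabla w\|=\|\nabla u\|$. Moreover,
\[
\Var_a(v)\le\Var_a(u),\qquad|w|\le2\beta_j,\qquad\E_a|w|\le\Var_a(u)/\beta_{j+1}.
\]
By~\eqref{eq:deficit}, the constant $\E_au$ contributes at most $2\beta_j\eta_J$. On $S_b$ we have $|W_J-1|\le3\kappa_j$. So~\eqref{eq:removed}, applied to $|w|$, gives
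\begin{equation}\label{eq:outer}
\bigl|\E_a[(W_J-1)w]\bigr|\le8h\|\nabla w\|+16\sqrt2\,\kappa\beta_j\Var_a(u)+2\beta_j\eta_J .
\end{equation}

If $J$ is a singleton, then $v$ contributes at most
\[
\beta_j\E_a|W_J-1|\le2\beta_j\P_a(S_b^c)\le2\beta_j\bigl(4h\xi(J)+\P_a(T_J)\bigr)\le8\beta_j\eta_J,
\]
and~\eqref{eq:ind} follows.

Otherwise let $m$ be the midpoint of $J$, and let $\bar v=\E_mv$. Then
\begin{multline*}
\E_a[(W_J-1)v]=\E_a[(W_J-W_{J_0}W_{J_1})v]\\
+\E_a[(W_{J_0}-1)\bar v]+\E_a\bigl[W_{J_0}\E_m[(W_{J_1}-1)v]\bigr].
\end{multline*}
Since $W_J\ge W_{J_0}W_{J_1}$, the first term is bounded in absolute value, using~\eqref{eq:deficit}, by
\[
\beta_{j+1}\bigl(1-\E_a[W_{J_0}W_{J_1}]\bigr)\le\beta_{j+1}(2\eta_{J_0}+4\E_a\eta_{J_1}).
\]
Apply the induction hypothesis to the other two terms, recalling that $W_{J_0}\le e^{\kappa_j}1_{S_m}$. We have $\Var_a(\bar v)+\E_a\Var_m(v)=\Var_a(v)$. By the definition of $\xi(J)$,
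\[
\|\nabla\bar v\|+\E_a\|\nabla v(x_{J_0},\cdot)\|\le\|\nabla v\|+2\beta_{j+1}\xi(J).
\]
So these two terms contribute at most
\[
e^{2\kappa_j}\bigl(8h\|\nabla v\|+16\beta_j\eta_J+80\kappa\beta_{j+1}\Var_a(u)+\cR_{J_0}+\E_a\cR_{J_1}\bigr).
\]
Adding all the contributions, including~\eqref{eq:outer}, and using $80/\sqrt2+16\sqrt2<80$, we obtain~\eqref{eq:ind}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Take $\kappa=\delta/4000$ and $\kappa'=640\kappa\le1/12$. Write $I_i=[b_{i-1},b_i)$, so that $b_0=0$ and $b_r=s$. Each $I_i$ is a left block whose right sibling contains $s$. Fix a set $U$ of label sequences. Let $u_i(x)=1$ if $x\notin F_s(\Lambda^i)$ and $(\Lambda^i_0(x),\dots,\Lambda^i_s(x))\in U$, and let $u_i(x)=0$ otherwise. Then
\begin{equation}\label{eq:u}
\bigl|\E u_i-\mu_s(\Lambda^i)(U)\bigr|\le6M\bar p(\Lambda^i),
\end{equation}
and $u_i$ changes only across $s$-walls of $\Lambda^i$. Put $f_i=\E_{b_i}u_i$ and $f_i^-=\E_{b_i}u_{i-1}$.

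\smallskip\noindent\emph{One step.}
Fix $i$, and apply Lemma~\ref{lem:skeleton} with $I=I_i$, $\Lambda=\Lambda^{i-1}$ and $\Lambda'=\Lambda^i$. Write $a=b_{i-1}$. As functions on $\T^I$, each with the walls of its own hierarchy, $f_i^-$ and $f_i$ satisfy $\|\nabla f_i^-\|\le\xi(\hat I)$ and $\|\nabla f_i\|\le\xi'(\hat I)$.

Let $x\in S_{b_i}$ and suppose that none of $x,x\pm\h$ is exposed for either hierarchy. If $u_{i-1}(x)\ne u_i(x)$, then $[x-\h,x+\h]$ is $s$-cut for $\Lambda$, by~\eqref{eq:close}. Its staircase then contains an $s$-wall that is not a $b_i$-wall, which has conditional probability at most $2h\xi(\hat I)$. Hence $\E_a[W|f_i-f_i^-|]$ is an error term.

We conclude that there is an error term $\cR_i$ such that, for every $x_{<a}$ and every $2$-Lipschitz $\varphi:[0,1]\to[0,1]$,
\begin{equation}\label{eq:step}
\bigl|\E_a\varphi(f_i)-\E_a\varphi(f_i^-)\bigr|\le\kappa'\bigl(\Var_a(f_i)+\Var_a(f_i^-)\bigr)+\cR_i .
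\end{equation}
Note that $\E_af_i^-=f_{i-1}$, and put $q_i=\E_a(f_i-f_{i-1})^2\ge\Var_a(f_i)$. Taking $\varphi(t)=(t-f_{i-1})^2$ in~\eqref{eq:step} gives $\Var_a(f_i^-)\le2q_i+2\cR_i$. Taking $\varphi(t)=t$ then gives
\begin{equation}\label{eq:drift}
|\E_af_i-f_{i-1}|\le3\kappa'q_i+2\cR_i .
\end{equation}
Consequently,
\begin{equation}\label{eq:energy}
\E_af_i^2-f_{i-1}^2\ge q_i-2|\E_af_i-f_{i-1}|\ge q_i/2-4\cR_i .
\end{equation}

\smallskip\noindent\emph{Summing the steps.}
Let $\mathcal L_i$ be the event that, for every $k\le i$, the block $I_k$ is light for both $\Lambda^{k-1}$ and $\Lambda^k$. It is determined by $x_{<b_{i-1}}$. The stopped process $f_0+\sum_{k\le i}1_{\mathcal L_k}(f_k-f_{k-1})$ takes values in $[0,1]$. So~\eqref{eq:energy} implies $\sum_i\E[1_{\mathcal L_i}q_i]\le2+8\sum_i\E[1_{\mathcal L_i}\cR_i]$. By~\eqref{eq:drift},
\begin{equation}\label{eq:total}
|\E u_r-\E u_0|\le6\kappa'+4\sum_i\E[1_{\mathcal L_i}\cR_i]+\P(\mathcal L_r^c).
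\end{equation}

For a hierarchy $\Lambda$, let $\nu_s(\Lambda)$ be the probability that $\omega(I)\ge|I|/(32\rho)$ for some block $I$ of $s$. Hierarchies that are $I_k$-close have identical labels at all stages $t\le b_{k-1}$. Hence $\omega(I_i)$ is the same for $\Lambda^i$ and for $\Lambda^r$. Lemma~\ref{lem:heavy}, applied to the pairs $(\Lambda^{i-1},\Lambda^i)$ and $(\Lambda^i,\Lambda^i)$, gives
\[
\P(\mathcal L_r^c)\le\nu_s(\Lambda^r)+CM\sum_i\bar p(\Lambda^i).
\]
Since $6\kappa'\le\delta$, inequalities~\eqref{eq:u} and~\eqref{eq:total} prove the second assertion with
\[
X_{s,i}(\Lambda)=CM^2\bar p+C\sum_{I\in\{I_i,I_{i+1}\}}\frac{\E[Y_I1_{\{I\text{ light}\}}]}{|I|}+1_{\{i=r\}}\nu_s(\Lambda),
\]
where $I_0$ and $I_{r+1}$ are omitted.

It remains to sum over $s$ and $i$. The first terms give at most $CM^3(K+1)\bar p\le CQ\bar p$. A left block $I$ is a block of exactly $|I|$ values of $s$, so the second terms give at most $C\omega$, by Lemma~\ref{lem:sum}. For the last terms, choose $s\in[0,M)$ uniformly and descend through the blocks $J\ni s$, revealing the coordinates to the left of $J$. By~\eqref{eq:omega}, $\omega(J)/|J|$ is a non-negative supermartingale starting at $\omega/M$. In the event defining $\nu_s$, it is at least $1/(64\rho)$ at $J=\hat I$. The maximal inequality gives $\sum_s\nu_s\le64\rho\omega$. Finally, $\omega\le4Q\bar p$ by Proposition~\ref{prop:walls}(C).
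\end{proof}

\section{Proof of the lower bound}\label{sec:main}

The digraph describes particles that walk on expanders and pay for their steps from $M$ tanks. Each arc refills all the tanks by one unit. A cycle must move many particles at each of $\Omega(K)$ scales, and one tank pays for all of these scales. This makes the cycles long. On the other hand, a small feedback set would yield labels that decrease along almost every step of an expander, which is impossible.

From now on $K$ is large, $B=M^{10}$ and $R=Q/\e$, where $1/\e$ is a large integer constant chosen at the end. Terms $o(1)$ refer to $K\to\infty$. Let $\F$ be a prime field with $2^B\le|\F|\le2^{B+1}$. Let $\mathsf P$ be a simple $d$-regular graph, with $d$ an absolute constant and $B^2\le|\mathsf P|\le B^3$, whose normalized adjacency operator $\mathsf A$ has norm at most $1/8$ on mean-zero functions. Such graphs exist by~\cite{LPS}.

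A \emph{color} is an integer $s\in[1,M)$ such that at least $K/2$ of the $K$ binary digits of $s-1$ are zero. There are at least $M/2$ colors. For each color $s$ we will choose a map $a_s$ from the vertices of $\mathsf P$ to the subspace $\F^{[s,M)}$ of $\F^{[0,M)}$.

There are $M$ \emph{particles} of each color. A \emph{position} of a particle of color $s$ is a triple $(v,w,i)$, where $(v,w)$ is an oriented edge of $\mathsf P$ and $i\in\{0,\dots,r(s)\}$ is the \emph{phase}. A \emph{configuration} $z$ consists of a vector $\gamma\in\F^{[0,M)}$ and the positions of all particles. A particle of color $s$ can take three kinds of steps.
\begin{itemize}
\item A \emph{toll} at the $i$-th block of $s$ changes its phase from $i-1$ to $i$, or from $i$ to $i-1$.
\item A \emph{gate} takes it from $(v,w,r(s))$ to any $(w,w',0)$, and adds $a_s(w)$ to $\gamma$.
\item A \emph{reverse gate} is the inverse of any gate.
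\end{itemize}
A \emph{passage} is a minimal part of a particle's trajectory that goes by tolls from phase $0$ to phase $r(s)$, or from $r(s)$ to $0$.

Item (A) of the next lemma is the zig-zag argument of~\cite{RVW,ALW}. Item (B) is a variant of Schulman's tree codes~\cite{Sch}.

\begin{lemma}\label{lem:code}
For an absolute constant $c_0>0$, the maps $a_s$ can be chosen so that the following hold for every color $s$.
\begin{enumerate}[label=(\Alph*)]
\item Let $D_s$ be the digraph on triples $(v,w,\gamma)$, where $(v,w)$ is an oriented edge and $\gamma$ lies in a fixed coset of $\F^{[s,M)}$, with arcs $(v,w,\gamma)\to(w,w',\gamma+a_s(w))$. For every set of at most half the vertices of $D_s$, at least $1/12$ of the arcs starting in the set leave it.
\item Let $s<b\le M$. Suppose that all particles with colors in $[s,b)$ follow closed trajectories, with at most $c_0B(b-s)$ passages in total. Suppose also that color $s$ uses at least one gate and no reverse gate. Then the resulting change of $\gamma$ is non-zero on $[s,b)$.
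\end{enumerate}
\end{lemma}

\begin{proof}
Choose all the $a_s(w)$ independently and uniformly.

(A) By Hoeffding's inequality and a union bound, with probability at least $1-4M|\F|^Me^{-|\mathsf P|/64}=1-o(1)$ we have $|\E_w\chi(a_s(w))|\le1/4$ for all $s$ and all non-trivial characters $\chi$ of $\F^{[s,M)}$. Let $\mathsf D$ denote multiplication by $\chi(a_s(w))$. The cube of the walk operator of $D_s$ maps $f(v,w)\chi(\gamma)$ to $(\mathsf{DADAD}\bar f)(w)\chi(\gamma)$, where $\bar f(w)$ is the average of $f(w,w')$ over the neighbors $w'$. For non-trivial $\chi$, separating the projection onto constants in each copy of $\mathsf A$ gives $\|\mathsf{ADA}\|\le\frac14+\frac28$. For trivial $\chi$ and mean-zero $f$, use the bound on $\mathsf A$. So the cube of the walk operator has norm at most $1/2$ on mean-zero functions. A walk started uniformly in a set of density at most $1/2$ is therefore outside the set after three steps with probability at least $1/4$. The uniform measure is stationary, so the one-step exit probability is at least $1/12$.

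(B) Between consecutive passages, a particle uses only gates at a single vertex $w$, alternately forward and in reverse. Their net effect is $0$ or $\pm a_s(w)$ for color $s$, and it is determined by the two passages. A closed trajectory with no passage has no effect. So the change of $\gamma$ is an integer combination of the vectors $a_{s'}(w)$ that is determined by the particles' sequences of passages. With $\ell=\lfloor c_0B(b-s)\rfloor$, the number of choices for the starting vertices, the numbers of passages, and the successive passages is at most
\[
|\mathsf P|^{M(b-s)}\cdot2^{\ell+M(b-s)}\cdot(2d)^\ell\le2^{B(b-s)/2},
\]
provided that $c_0$ is small. The coefficients of color $s$ lie in $[0,\ell]$ and are not all zero, and $\ell<|\F|$. Hence each combination is uniformly distributed on the coordinates $[s,b)$, and vanishes there with probability at most $2^{-B(b-s)}$. The total probability of failure is at most $M^22^{-B/2}=o(1)$.
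\end{proof}

A \emph{state} consists of a configuration $z$, \emph{tanks} $x\in\{0,\dots,R-1\}^M$, and \emph{counters} $\theta\in\{0,\dots,2^B-1\}^{M+1}$. The tanks and counters are called \emph{registers}, and are ordered as
\[
\theta_0,\ x_0,\ \theta_1,\ x_1,\ \dots,\ x_{M-1},\ \theta_M .
\]
The following moves are allowed whenever all registers stay in range.
\begin{enumerate}[label=(\roman*)]
\item Lower one tank by $1$.
\item A \emph{tick at $t$}: lower $\theta_t$ by any positive amount, and set all later registers arbitrarily.
\item Perform a toll at a block $I$, and subtract $\h_I$ from $x$.
\item Perform a gate of color $s$, and set $\theta_s$ and all later registers arbitrarily.
\item Perform a reverse gate of color $s$ together with a tick at $s-1$.
\item A \emph{refill}: add $\1$ to $x$, and lower $\theta_M$ by $1$.
\end{enumerate}
Moves (i)--(v) are \emph{free}. The vertices of $G$ are the states. An arc of $G$ consists of one refill followed by any sequence of free moves. The use of a high-dimensional grid, in which one vertex serves many directions, goes back to the multicut example of Saks, Samorodnitsky and Zosin~\cite{SSZ}. The number $n$ of states satisfies
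\begin{equation}\label{eq:n}
2MB\le\log_2n\le3MB,\qquad\text{and hence}\qquad\log\log n=\Theta(K).
\end{equation}

\begin{lemma}\label{lem:girth}
Every non-empty closed sequence of moves contains at least $c_0QBK/4$ refills.
\end{lemma}

\begin{proof}
If there is no move of type (iv), then $\theta$ is lexicographically non-increasing, and so constant. Only moves (i) and (iii) then occur. They decrease $\sum_ix_i$, which is impossible.

Let $s$ be the least color of a move of type (iv). Then $\theta_{<s}$ is lexicographically non-increasing, and so constant. Thus there is no tick at any $t<s$, and no reverse gate of color at most $s$. In particular, the tank $x_{s-1}$ is never reset, and the colors below $s$ do not change $\gamma$.

Suppose that the binary digit of $2^k$ in $s-1$ is zero. Let $b$ be the right endpoint of the block of length $2^{k+1}$ containing $s-1$, so that $b-s\ge2^k$. Colors $s'\ge b$ do not affect $\gamma$ on $[s,b)$. By Lemma~\ref{lem:code}(B), the number $n_k$ of passages with colors in $[s,b)$ is at least $c_0B2^k$.

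A passage of color $s'\ge s$ takes at least $Q2^{-k'}$ from $x_{s-1}$, where $k'$ is the highest digit in which $s'$ and $s-1$ differ. It is counted in $n_k$ only if $k\ge k'$. So the total amount taken from $x_{s-1}$ is at least
\[
\frac Q2\sum_k2^{-k}n_k\ge\frac Q2\cdot\frac K2\cdot c_0B,
\]
where $k$ runs over the zero digits of $s-1$. Each refill returns one unit.
\end{proof}

We now turn a feedback set into hierarchies. The rounding in the proof is a deterministic form of sliding-window min-hashing~\cite{SWA}.

\begin{lemma}\label{lem:labels}
If $\fvs(G)\le\e^2Mn/Q$, then there are hierarchies $\Lambda^z$, one for each configuration $z$, and a set of \emph{good} configurations of density at least $1-2^{-M}$, with the following properties.
\begin{enumerate}[label=(\Alph*)]
\item $\E_z\,p(\Lambda^z)\le3\e^2M/Q$.
\item If $z,z'$ are good and differ by a toll at $I$, then $\Lambda^z$ and $\Lambda^{z'}$ are $I$-close.
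\item If $z,z'$ are good and a gate of color $s$ takes $z$ to $z'$, then $\Lambda^z_{<s}=\Lambda^{z'}_{<s}$ and $\Lambda^z_s>\Lambda^{z'}_s$ everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be a smallest feedback vertex set. The free moves, together with the refills that start outside $Z$, form an acyclic digraph. Indeed, a cycle in it would contain a refill by Lemma~\ref{lem:girth}, and would give a closed walk in $G-Z$. Let $g$ be a function from the states to $\{1,\dots,n\}$ that strictly decreases along these moves.

Given $t,x,z$ and $\theta_{<t}$, let $\phi(\tau)=\phi_{t,x,z}(\tau)$ be the value of $g$ when $\theta_t=\tau$ and all later registers are zero. Extend $\phi$ to $\Z$ by constants. It is non-decreasing in $\tau$ and in $x$, and depends on $x$ only through $x_{<t}$.

\smallskip\noindent\emph{Choosing a scale.}
For a uniformly random state, let $E_t(\ell)$ be the event that $x+\1$ is in the cube and
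\[
\phi_{t,x,z}(\theta_t+\ell)\ge\phi_{t,x+\1,z}(\theta_t-\ell).
\]
These events increase with $\ell$. So there is $i\in\{1,\dots,M^6\}$ such that $L=2^{iM^2}$ and $L'=2\cdot2^{(i-1)M^2}$ satisfy
\[
\sum_t\bigl(\P(E_t(2L))-\P(E_t(L'))\bigr)\le(M+1)M^{-6}.
\]
The two translates of $E_t(L')$ obtained by replacing $\theta_t$ with $\theta_t\pm L$ are contained in $E_t(2L)$. Their probabilities are within $L2^{-B}$ of $\P(E_t(L'))$. Therefore, outside an event of probability $O(M^{-5})$,
\begin{equation}\label{eq:scale}
\text{for every $t$, the event $E_t(2L)$ implies both translates of $E_t(L')$.}
\end{equation}

\smallskip\noindent\emph{Rounding.}
A non-empty finite interval of positive integers has a unique element divisible by the largest power of $2$. This element is non-decreasing in each endpoint, since in a violation both selected elements would lie in both intervals. Let $\phi^*(\tau)$ be this element for the interval $[\phi(\tau-L),\phi(\tau+L)]$, and define
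\[
\Lambda^z_t(x)=\phi^*_{t,x,z}(\theta_t).
\]
For each $\theta$ and $z$, this is a hierarchy.

For $\tau\in[\tau_0,\tau_0+L]$ all these intervals contain $\phi(\tau_0)$. Hence $\phi^*(\tau)$ is a nearest multiple of some power of $2$, above or below $\phi(\tau_0)$. So the non-decreasing function $\phi^*$ has $O(\log n)$ jumps on $[\tau_0,\tau_0+L]$. Call $(\theta,z)$ \emph{good} if all counters are more than $3L$ from the ends of their range, and $\phi^*_{t,x,z}$ is constant on $[\theta_t-L',\theta_t+L']$ for all $t$ and $x$. This fails with probability
\[
O\bigl(ML2^{-B}+MR^M(L'/L)\log n\bigr)\le2^{-2M}.
\]
For two functions $\phi,\tilde\phi$ of stage $t$ that belong to good pairs with the same $\theta$,
\begin{equation}\label{eq:compare}
\phi(\tau+L')\ge\tilde\phi(\tau-L')\text{ for both }\tau=\theta_t\pm L\ \Longrightarrow\ \phi^*(\theta_t)\ge\tilde\phi^*(\theta_t).
\end{equation}
Indeed, the hypothesis gives $\phi^*(\theta_t+L')\ge\tilde\phi^*(\theta_t-L')$.

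\smallskip\noindent\emph{The three properties.}
Suppose that a state lies outside $Z$, that $(\theta,z)$ is good, and that $x+\1$ is in the cube. A tick at $t$, the refill at this state, and another tick at $t$ show that $E_t(2L)$ holds for every $t$. By~\eqref{eq:scale}, \eqref{eq:compare} and monotonicity, $\Lambda^z(x)=\Lambda^z(x+\1)$ outside the exceptional event. Thus $\E_{\theta,z}\,p(\Lambda^z)\le\e^2M/Q+O(M^{-5})$. By Markov's inequality we can fix $\theta$ so that (A) holds and $(\theta,z)$ is good for all but a $2^{-M}$ fraction of the configurations $z$.

For (B), let $y_{<t}=(x-\h_I)_{<t}$. Tick at $t$, filling all later tanks, perform the toll, and tick at $t$ again. This shows $\phi_{t,x,z}(\tau+L')\ge\phi_{t,y,z'}(\tau-L')$ for $\tau=\theta_t\pm L$. Apply~\eqref{eq:compare}, and then exchange $z$ and $z'$.

For (C), let $t<s$. Use the gate or its reverse in place of the toll, setting $\theta_{s-1}=1$ in the first tick if $t<s-1$. This gives both inequalities between $\Lambda_t^z$ and $\Lambda_t^{z'}$. Finally, the gate resets $\theta_s$ arbitrarily, so every value of $\phi_{s,x,z}$ exceeds every value of $\phi_{s,x,z'}$.
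\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that $\fvs(G)>\e^2Mn/Q$ for a suitable constant $\e$ and all large $K$. Suppose not, and take the hierarchies of Lemma~\ref{lem:labels}. Then
\begin{equation}\label{eq:cost}
R\,\E_zp(\Lambda^z)\le3\e M,\qquad Q\,\E_z\bar p(\Lambda^z)\le4\e M .
\end{equation}
Choose uniformly a color $s$, a particle of this color, and a configuration $z$ in which this particle has phase $0$. Let $z^i$ be obtained from $z$ by changing that phase to $i$, and put $r=r(s)$. Write $\alpha(z)=\alpha_s(\Lambda^z)$. Put
\[
\Delta(z)=d_{\mathrm{TV}}\bigl(\mu_s(\Lambda^z),\mu_s(\Lambda^{z^r})\bigr)
\]
if all the $z^i$ are good, and $\Delta(z)=1$ otherwise.

\smallskip\noindent\emph{Upper bounds on $\alpha$ and $\Delta$.}
Given $s$ and $i$, the density of the law of $z^i$ with respect to the uniform measure is $r+1$ times the fraction of particles of color $s$ in phase $i$. This density has mean $1$ and variance at most $K/M$. So the expectation of a $[0,1]$-valued function of $z^i$ is within $\sqrt{K/M}$ of its uniform average.

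Apply this to $\alpha_s$, to the indicator of the configurations that are not good, and to $\min\{1,X_{s,i}\}$ from Theorem~\ref{thm:stab} with $\delta=1/200$. There are at least $M/2$ colors, so Lemma~\ref{lem:entropy}, Theorem~\ref{thm:stab} and~\eqref{eq:cost} give
\begin{equation}\label{eq:upper}
\E\alpha\le12\e+o(1),\qquad\E\Delta\le\tfrac1{200}+8C_\delta\e+o(1).
\end{equation}

\smallskip\noindent\emph{A lower bound.}
Fix $s$, the particle, the positions of all other particles, and $\gamma_{<s}$. The remaining choices of $z$ are the vertices of $D_s$. An arc $z\to z'$ of $D_s$ is a gate from $z^r$ to $z'$. For a label sequence $\mathsf c$, let $w_z(\mathsf c)=\P(\Lambda^z_{<s}=\mathsf c)$. Let $\lambda_z(\mathsf c)$ be the most likely value used to define $\alpha(z)$, chosen arbitrarily if $w_z(\mathsf c)=0$. For an arc $z\to z'$ put
\[
\Theta(z,z')=\sum_{\mathsf c:\ \lambda_z(\mathsf c)>\lambda_{z'}(\mathsf c)}\min\{w_z(\mathsf c),w_{z'}(\mathsf c)\}.
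\]
We claim that
\begin{equation}\label{eq:theta}
\Theta(z,z')\ge1-\alpha(z)-\alpha(z')-2\Delta(z)-\Delta(z').
\end{equation}
We may assume that $\Delta(z),\Delta(z')<1$, so that $z^r$ and $z'$ are good. By Lemma~\ref{lem:labels}(C), a random $x$ has a common label $\mathsf c=\Lambda^{z^r}_{<s}(x)=\Lambda^{z'}_{<s}(x)$. With probability at least $1-\alpha(z)-\Delta(z)-\alpha(z')$,
\[
\lambda_z(\mathsf c)=\Lambda_s^{z^r}(x)>\Lambda_s^{z'}(x)=\lambda_{z'}(\mathsf c).
\]
The law of $\mathsf c$ is $w_{z'}$, which is within $\Delta(z)$ of $w_z$ in total variation. This proves~\eqref{eq:theta}.

Now fix $\mathsf c$ and $t>0$, and let $A=\{z:w_z(\mathsf c)>t\}$. Let $A'$ consist of $\min\{|A|,\lfloor|D_s|/2\rfloor\}\ge|A|/3$ elements of $A$ with the smallest values of $\lambda_z(\mathsf c)$. An arc leaving $A'$ either leaves $A$ or does not decrease $\lambda_z(\mathsf c)$. By Lemma~\ref{lem:code}(A), at most $35/36$ of the arcs starting in $A$ stay in $A$ and decrease $\lambda_z(\mathsf c)$. Integrating over $t$ and summing over $\mathsf c$, we find that the average of $\Theta$ over the arcs is at most $35/36$. Since $D_s$ is regular, \eqref{eq:theta} gives
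\[
2\E\alpha+3\E\Delta\ge\tfrac1{36}.
\]
As $3/200<1/36$, this contradicts~\eqref{eq:upper} when $\e$ is a small enough constant and $K$ is large.

By Lemma~\ref{lem:girth}, the girth $g$ of $G$ is at least $c_0QBK/4$. By~\eqref{eq:n},
\begin{equation}\label{eq:gap}
\frac{\fvs(G)}{\fvs^*(G)}\ge\frac{g\cdot\fvs(G)}n\ge\frac{c_0\e^2}4MBK=\Omega(\log n\log\log n).
\end{equation}
Increasing $K$ by one multiplies $\log n$ by a bounded factor. So adding isolated vertices gives examples of every sufficiently large order.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The upper bounds are proved in~\cite{Sey,ENSS,BFHL}. For the lower bounds, replace each vertex $v$ of $G$ by an arc $v^-\to v^+$ of length $1$, and each arc $u\to v$ by an arc $u^+\to v^-$ of length $n^{-2}$. In a feedback arc set, any arc entering $v^-$ may be replaced by $v^-\to v^+$. So every feedback arc set has at least $\fvs(G)$ arcs. Putting weight $1/g$ on each arc $v^-\to v^+$ gives a fractional solution of value $n/g$, and~\eqref{eq:gap} proves the first assertion.

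Let $D=g/2$. The distance from $v^+$ to $v^-$ is at least $g-1>D$. So every set in the support of a decomposition with parameter $D$ is a feedback arc set. If the loss is $L$, the expected size of this set is at most $L(n+1)/D$. Hence $L\ge g\cdot\fvs(G)/(4n)$, and~\eqref{eq:gap} applies again.
\end{proof}

\section{Remarks}

The proof of Theorem~\ref{thm:stab} avoids a loss depending on $K$ at three points.
\begin{enumerate}[label=\alph*)]
\item The mass of the skeleton measure is corrected at every block, within the two-sided bounds~\eqref{eq:W}. This allows the test function to be centered and truncated at every depth, so that errors at depth $j$ carry the weight $2^{-j/2}$. It is the counterpart of the balancing step in~\cite{Men}.
\item Lemma~\ref{lem:sum} charges the thin parts of the cells, at all scales together, to a constant multiple of the weight of the walls.
\item The remaining error at each scale is a conditional variance, and these variances have a bounded sum by~\eqref{eq:energy}.
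\end{enumerate}

Theorem~\ref{thm:main} concerns the cycle relaxation. It does not exclude better approximation algorithms based on stronger relaxations. Our digraphs also have large degrees, and we prove only that a fraction $1/\operatorname{polylog}(n)$ of their vertices must be deleted. We do not know whether there are bounded-degree digraphs of girth $\Omega(\log n\log\log n)$ in which every feedback vertex set has linear size.

\begin{thebibliography}{99}

\bibitem{ALW} N.~Alon, A.~Lubotzky and A.~Wigderson, \emph{Semi-direct product in groups and zig-zag product in graphs: connections and applications}, FOCS 2001.

\bibitem{AF} S.~An and A.~Filtser, \emph{Directed low diameter decomposition for structured digraphs}, arXiv:2606.31560.

\bibitem{Bar04} Y.~Bartal, \emph{Graph decomposition lemmas and their role in metric embedding methods}, ESA 2004.

\bibitem{Bar21} Y.~Bartal, \emph{Advances in metric Ramsey theory and its applications}, arXiv:2104.03484.

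\bibitem{BNW} A.~Bernstein, D.~Nanongkai and C.~Wulff-Nilsen, \emph{Negative-weight single-source shortest paths in near-linear time}, FOCS 2022.

\bibitem{BFHL} K.~Bringmann, N.~Fischer, B.~Haeupler and R.~Latypov, \emph{Near-optimal directed low-diameter decompositions}, ICALP 2025, arXiv:2502.05687.

\bibitem{ENSS} G.~Even, J.~Naor, B.~Schieber and M.~Sudan, \emph{Approximating minimum feedback sets and multicuts in directed graphs}, Algorithmica 20 (1998), 151--174.

\bibitem{FRT} J.~Fakcharoenphol, S.~Rao and K.~Talwar, \emph{A tight bound on approximating arbitrary metrics by tree metrics}, J. Comput. System Sci. 69 (2004), 485--497.

\bibitem{Fuj} S.~Fujishige, \emph{Lexicographically optimal base of a polymatroid with respect to a weight vector}, Math. Oper. Res. 5 (1980), 186--196.

\bibitem{HHWZ} B.~Haeupler, R.~Hlad\'ik, S.~Wang and Z.~Zhang, \emph{Stronger directed low-diameter decompositions with sub-logarithmic diameter and separation}, arXiv:2509.24565.

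\bibitem{Li} J.~Li, \emph{Simpler and faster directed low-diameter decompositions}, arXiv:2505.10244.

\bibitem{LW} L.~H. Loomis and H.~Whitney, \emph{An inequality related to the isoperimetric inequality}, Bull. Amer. Math. Soc. 55 (1949), 961--962.

\bibitem{LPS} A.~Lubotzky, R.~Phillips and P.~Sarnak, \emph{Ramanujan graphs}, Combinatorica 8 (1988), 261--277.

\bibitem{Men} M.~Mendel, \emph{Dvoretzky-type theorem for Ahlfors regular spaces}, arXiv:2106.11737.

\bibitem{MN} M.~Mendel and A.~Naor, \emph{Ultrametric skeletons}, arXiv:1112.3416.

\bibitem{RVW} O.~Reingold, S.~Vadhan and A.~Wigderson, \emph{Entropy waves, the zig-zag graph product, and new constant-degree expanders}, Ann. of Math. 155 (2002), 157--187.

\bibitem{SSZ} M.~Saks, A.~Samorodnitsky and L.~Zosin, \emph{A lower bound on the integrality gap for minimum multicut in directed networks}, Combinatorica 24 (2004), 525--530.

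\bibitem{SWA} S.~Schleimer, D.~Wilkerson and A.~Aiken, \emph{Winnowing: local algorithms for document fingerprinting}, SIGMOD 2003.

\bibitem{Sch} L.~J. Schulman, \emph{Coding for interactive communication}, IEEE Trans. Inform. Theory 42 (1996), 1745--1756.

\bibitem{Sey} P.~D. Seymour, \emph{Packing directed circuits fractionally}, Combinatorica 15 (1995), 281--288.

\end{thebibliography}

\end{document}
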